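# Approach to equilibrium in complex-balanced reactions: a proof of the $t^{-d/2}$ law

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the lattice master equation for a network of mass-action reactions between particles with a common diffusion constant. The network conserves a mass, is complex balanced and has no boundary equilibrium. We prove that every local observable approaches its equilibrium value as $t^{-d/2}$, with an explicit amplitude and a power-law error. The result holds in every dimension, for reaction rates of any size, and from homogeneous initial states arbitrarily far from equilibrium. For $A+A\rightleftharpoons C$ and $A+B\rightleftharpoons C$ it turns the formulae of Rey and Cardy into theorems. It also covers correlated and deterministic initial states, aggregation, and reaction cycles without detailed balance. When the amplitude does not vanish, the approach is eventually monotonic.

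## 1. Introduction

Reactions between diffusing particles often relax more slowly than their rate equations predict. For reversible reactions such as $A+A\rightleftharpoons C$ and $A+B\rightleftharpoons C$, the rate equations give an exponential decay, and they fail in every dimension. The reason is that these reactions conserve mass. Long-wavelength fluctuations of the mass reach their equilibrium size only by diffusion, and the non-linear reaction terms pass this slowness on to the mean densities.

Can the resulting power law, with its amplitude, be deduced from the master equation when the system starts far from equilibrium? And for which reactions does it hold?

The $t^{-d/2}$ decay was predicted by Zeldovich and Ovchinnikov [1], and obtained in general dimension from fluctuation arguments and closures [2, 3]. Rey and Cardy [4] computed the amplitude for the two reactions above from Langevin equations. Their calculation replaces the field-dependent noise variance by its mean, and iterates the equations as a formal series with no bound on the remainder. Gopich, Ovchinnikov and Szabo [5] found the amplitudes of bimolecular reactions for arbitrary diffusion constants, and Lux *et al* [6] described the same mechanism after a general quench. Both works rest on fluctuating hydrodynamics. Gopich and Agmon [7] treated a single binding site directly.

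In probability theory, sharp $t^{-d/2}$ asymptotics are known for the decay of variances *in the stationary state* of zero-range and exclusion processes [8–10]. Those estimates do not apply to a quench, whose initial state becomes singular with respect to equilibrium as the volume grows. We know of no proof of the Rey–Cardy formulae in that situation.

The paper is arranged as follows. In section 2 we define the model and state the main result. For a local observable $F$ it reads

$$
\langle F\rangle_t=\hat F(\bar\chi)+\tfrac12\operatorname{tr}\!\big[\hat F''(\bar\chi)(\Sigma_0-\Sigma_\infty)\big](8\pi Dt)^{-d/2}+O(t^{-d/2-\delta}). \tag{1}
$$

Here $\hat F(\chi)$ is the equilibrium average of $F$ as a function of the conserved densities, whose mean is $\bar\chi$. The matrices $\Sigma_0$ and $\Sigma_\infty$ are the initial and equilibrium covariances of the conserved quantities per site.

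Section 3 contains the main new step. We show that, on cubes slightly smaller than $\sqrt t$, the law at time $t$ is bounded by a power of $t$ times the equilibrium law, up to an error smaller than any prescribed power. In section 4 we prove decay estimates in equilibrium in every $L^q$, use this bound to carry them over to the quench, and obtain (1). Particular reactions are treated in section 5, and section 6 discusses what remains open.

## 2. Complex-balanced reactions

### 2.1 The model and the result

Let $\eta_{x,i}$ be the number of particles of species $i=1,\dots,S$ at the site $x$ of the torus $(\mathbb Z/N\mathbb Z)^d$. Each particle hops to each neighbouring site at rate $D$. A finite list of reactions $y\to y'$, with $y,y'\in\mathbb N^S$, acts at every site with the rates

$$k_{yy'}\prod_i\frac{\eta_{x,i}!}{(\eta_{x,i}-y_i)!}.$$

We write $\mathcal L$ for the generator, $P_t=e^{t\mathcal L}$, $\nu_t$ for the law at time $t$, and $\langle\cdot\rangle_t$ for its average. Operations on vectors are componentwise, with $z^y=\prod z_i^{y_i}$ and $|z|=\sum|z_i|$.

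The conservation laws form the space $\mathcal V$ of vectors orthogonal to every $y'-y$. Let the rows of the matrix $W$ be a basis of $\mathcal V$, and put $\chi_x=W\eta_x$ and $\bar\chi=\langle\chi_0\rangle_0$. We assume the following.

**(H1)** Some vector of $\mathcal V$ has all its components positive.

**(H2)** There is $\rho\in(0,\infty)^S$ with $W\rho=\bar\chi$ such that the flow $\kappa_{yy'}=k_{yy'}\rho^y$ satisfies $\sum_{y'}\kappa_{yy'}=\sum_{y'}\kappa_{y'y}$ for every $y$. This is complex balance [11], and detailed balance is a special case.

**(H3)** If $z\in[0,\infty)^S$, $Wz=\bar\chi$, and $(z/\rho)^y=(z/\rho)^{y'}$ for every reaction, then $z=\rho$. This excludes boundary equilibria.

**(H4)** The law $\nu_0$ is translation invariant. For a constant $C_0$ it satisfies $\sum_x(1+|x|)\,|\mathrm{Cov}_0(\eta_0,\eta_x)|\le C_0$ and

$$
\log\Big\langle\exp\sum_x\theta_x\cdot(\eta_x-\langle\eta_0\rangle_0)\Big\rangle_0\le C_0\sum_x|\theta_x|^2\quad\text{whenever }\max_x|\theta_x|\le 1/C_0 .
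$$

Condition (H4) holds for Poisson states of any densities, for constant configurations, and for Poisson states of bounded clusters. It does not require closeness to equilibrium.

The product Poisson measure $\mu$ with means $\rho$ is stationary [12]. So is the one with means $\rho e^\theta$, for $\theta\in\mathcal V$, since it differs from $\mu$ by a conserved factor. Near $\theta=0$ these equilibria can be labelled by $\chi=W\rho e^\theta$.

A *local observable* is a function $F$ of the occupation numbers in a fixed finite set, with at most polynomial growth. We denote by $\hat F(\chi)$ its average in the equilibrium labelled $\chi$, and set

$$
\Sigma_0=\sum_x\mathrm{Cov}_0(\chi_0,\chi_x),\qquad \Sigma_\infty=W\operatorname{diag}(\rho)W^{T}.
$$

**Theorem 1.** *Assume (H1)–(H4), and let $d\ge1$ and $\delta<\min(1/2,d/4)$. Then (1) holds for every local observable and all $1\le Dt\le N$. The constant in the error does not depend on $N$.*

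The formula therefore holds for every infinite-volume limit as well.

We set $D=1$ until section 5. Constants $c,C$ never depend on $N$, and $O(t^{-\infty})$ denotes a quantity that is $O(t^{-K})$ for every $K$. It is enough to consider large times.

### 2.2 The formalism

The symbols $E$, $(\cdot,\cdot)$ and $\|\cdot\|_q$ refer to $\mu$, and $\|\cdot\|=\|\cdot\|_2$. We write $E_\Lambda$ for the conditional expectation given the configuration in $\Lambda$, and $\operatorname{Ent}f=E[f\log(f/Ef)]$. The lattice heat kernel, the kernel of $e^{t\Delta}$, is $G_t$.

Let $T_{x,i}u$ be the function $u$ evaluated after adding a particle $i$ at $x$. For a bond $b=(x,x')$, put

$$
\partial_{x,i}=T_{x,i}-1,\qquad \nabla_{b,i}=T_{x,i}-T_{x',i},\qquad \nabla_x^{yy'}=T_x^y-T_x^{y'} .
$$

The Poisson identity $E[\eta_{x,i}u]=\rho_iE[T_{x,i}u]$ gives

$$
\mathcal E(v,u):=-(v,\mathcal Lu)=\sum_{b,i}\rho_i(\nabla_{b,i}v,\nabla_{b,i}u)+\sum_{x,\,y\to y'}\kappa_{yy'}(T_x^yv,\nabla_x^{yy'}u). \tag{2}
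$$

By (H2) the flow $\kappa$ is a sum of cycles. On a cycle through $y_0$ we may replace $T_x^yv$ by $T_x^yv-T_x^{y_0}v$. Hence

$$
\mathcal D(u):=\mathcal E(u,u)=\sum\rho_i\|\nabla_{b,i}u\|^2+\tfrac12\sum\kappa_{yy'}\|\nabla_x^{yy'}u\|^2,\qquad \mathcal E(v,u)^2\le C\,\mathcal D(v)\mathcal D(u).
$$

The forms $\mathcal E_\Lambda$ and $\mathcal D_\Lambda$ keep only the bonds and reactions inside $\Lambda$.

The last inequality makes $P_s$ a bounded analytic semigroup on $L^2$, uniformly in $N$. It is also a contraction on $L^1$ and $L^\infty$. Stein's interpolation theorem [13] then gives, for $1<q<\infty$,

$$
\mathcal D(P_su)\le Cs^{-1}\|u\|^2,\qquad \|\mathcal L^jP_su\|_q\le C_{j,q}\,s^{-j}\|u\|_q . \tag{3}
$$

By (H1) the state space splits into finite closed classes. This fact and the moment bounds below justify all differentiations under infinite sums.

### 2.3 Conservation laws

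**Lemma 2.** *For each $v\in\mathcal V$, all $t\ge0$, and all real $\theta_x$ with $|\theta_x|\le c$,*

$$\log\Big\langle\exp\sum_x\theta_x\,v\cdot(\eta_x-\rho)\Big\rangle_t\le C\sum_x\theta_x^2 .$$

*Proof.* By (H1), $v$ is a difference of positive vectors of $\mathcal V$. By Cauchy–Schwarz and scaling we may assume $0<v_i\le1$.

Define $e^{\theta(\tau)}=G_{t-\tau}*e^{\theta}$ and $Z_\tau=\exp\sum_x\theta_x(\tau)\,v\cdot\eta_x$. Reactions do not change $Z_\tau$. Since $e^{v_iu}-1\le v_i(e^u-1)$ for all real $u$,

$$
\dot Z_\tau+\mathcal LZ_\tau\le Z_\tau\sum_xv\cdot\eta_x\Big[\dot\theta_x+\sum_{x'\sim x}(e^{\theta_{x'}-\theta_x}-1)\Big]=0 .
$$

Thus $\langle Z_t\rangle_t\le\langle Z_0\rangle_0$. We have $|\theta(0)|\le C\,G_t*|\theta|$ and

$$\sum\theta_x(0)\le\sum(e^{\theta_x}-1)\le\sum(\theta_x+\theta_x^2).$$

The claim now follows from (H4). ∎

Put $Y_\Lambda=|\Lambda|^{-1/2}\sum_{x\in\Lambda}(\chi_x-\bar\chi)$. The lemma gives, uniformly in time,

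$$
\Big\langle e^{c\sum_{x\in\Lambda}|\eta_x|}\Big\rangle_t\le e^{C|\Lambda|},\qquad \nu_t(|Y_\Lambda|>u)\le Ce^{-c\min(u^2,\;u|\Lambda|^{1/2})}. \tag{4}
$$

The same bounds hold for $\mu$.

## 3. Comparison with the equilibrium state

The aim of this section is the following estimate.

**Proposition 3.** *Let $0<\gamma<1/4$ and $K>0$. There is $K'$ such that, for all large $t\le N$ and all $\tau\in[t/2,t]$,*

$$
\nu_\tau(\mathcal A)\le t^{K'}\mu(\mathcal A)+t^{-K}
$$

*for every event $\mathcal A$ that depends only on a cube of side $t^{1/2-\gamma}$.*

We use the local entropy balance of Holley and Stroock and of Fritz [14], together with an iteration over nested cubes similar to that of [15]. We apply them to a mixture of $\nu_\tau$ with $\mu$ in which $\nu_\tau$ has a very small weight. The entropy of this mixture is dominated by configurations that $\nu_\tau$ favours very strongly over $\mu$.

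### 3.1 A logarithmic Sobolev inequality

The next lemma combines a two-scale decomposition in the spirit of Lu and Yau [16] with a deterministic inequality of the kind used in [17].

**Lemma 4.** *Let $\Lambda$ be a cube of side $\ell\ge2$ and volume $V$, and let $\varphi\ge0$ depend only on $\Lambda$. Then*

$$
\operatorname{Ent}\varphi^2\le C\ell^2\mathcal D_\Lambda(\varphi)+CE\big[\varphi^2(\log V+|Y_\Lambda|^2)\big].
$$

*Proof.* Put $\mathbf m=\sum_{x\in\Lambda}\eta_x$, $z=\mathbf m/V$ and $X=\sqrt V(z-\rho)$, so that $Y_\Lambda=WX$. We may assume that the right-hand side is finite. Then $E[\varphi^2|X|^2]$ is finite too, by (H1).

Given $\mathbf m$, the particles are independent and uniform in $\Lambda$. The logarithmic Sobolev constant of a random walk in $\Lambda$ is at most $C\ell^2$, and it tensorizes [18]. Hence

$$
\mathcal I:=E\operatorname{Ent}(\varphi^2\,|\,\mathbf m)\le C\ell^2\mathcal D_\Lambda(\varphi).
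$$

The rest of the entropy is at most $E[-\varphi^2\log\mu(\mathbf m)]$. Stirling's formula gives $-\log\mu(\mathbf m)\le C(\log V+|X|^2)$. It therefore suffices to prove

$$
E[\varphi^2|X|^2]\le C\mathcal I+C\mathcal D_\Lambda(\varphi)+CE[\varphi^2(1+|Y_\Lambda|^2)]. \tag{5}
$$

For each reaction let $h(z)=e^{-|z|}[(z/\rho)^y-(z/\rho)^{y'}]$. This function is bounded and Lipschitz, and $(1+|z|)h^2\le C|z-\rho|^2$. We claim that

$$
|z-\rho|^2\le C|W(z-\rho)|^2+C\sum_{y\to y'}h(z)^2\qquad(z\ge0). \tag{6}
$$

For large $z$ this follows from (H1), and on compact sets away from $\rho$ it follows from (H3). Near $\rho$ it follows by linearization. Indeed, if $W\xi=0$ and every $h$ has zero derivative at $\rho$ in the direction $\xi$, then $\xi/\rho\in\mathcal V$, so $\xi\cdot(\xi/\rho)=0$ and $\xi=0$.

Fix a reaction. Let $R_y=(y!/\rho^y)\,\#\{x\in\Lambda:\eta_x=y\}$ and $R=R_y-R_{y'}$. The multinomial formula gives $E[R\,|\,\mathbf m]=Vh(z)+O(1)$, uniformly in $z$. Thus

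$$
VE[\varphi^2h^2]\le E[\varphi^2hR]+E\big[\varphi^2h\,(E[R|\mathbf m]-R)\big]+CE\varphi^2 .
$$

For the first term, use $E[uR_y]=\sum_xE[1_{\eta_x=0}T_x^yu]$, together with $R_y\le CV$ and $|T_x^yh-h|\le C/V$. Cauchy–Schwarz then gives

$$
\begin{aligned}
E[\varphi^2hR]&\le\sum_xE\big[1_{\eta_x=0}\,h\,\nabla_x^{yy'}\varphi^2\big]+CE\varphi^2\\
&\le C\,\mathcal D_\Lambda(\varphi)^{1/2}E[\varphi^2(1+|X|^2)]^{1/2}+CE\varphi^2 .
\end{aligned}
$$

For the second term, moving one particle changes $R$ by at most $C$. The bounded differences inequality [19] gives

$$\log E\big[e^{\lambda h(E[R|\mathbf m]-R)}\,\big|\,\mathbf m\big]\le C\lambda^2|\mathbf m|h^2\le C\lambda^2|X|^2 .$$

By the entropy inequality, the second term is at most $\mathcal I/\lambda+C\lambda E[\varphi^2|X|^2]$ for any $\lambda>0$.

Sum over the reactions and use (6). Taking $\lambda$ small and applying Young's inequality yields (5). ∎

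### 3.2 The entropy of the mixture

Fix $t$, and let $\varepsilon=t^{-K'}$, with $K'$ to be chosen. For $0\le\tau\le t$ consider

$$
\tilde\nu_\tau=\varepsilon\nu_\tau+(1-\varepsilon)\mu .
$$

This is again a translation-invariant solution of the master equation, and it satisfies (4). Let $f$ and $\tilde f=1-\varepsilon+\varepsilon f$ be the densities of $\nu_\tau$ and $\tilde\nu_\tau$ with respect to $\mu$. For a cube $\Lambda$ of side $L$, define

$$
g=E_\Lambda\tilde f,\qquad H_L=\operatorname{Ent}g=E\Phi(g),\qquad \mathcal D_L=\mathcal D_\Lambda(\sqrt g),
$$

where $\Phi(u)=u\log u-u+1$. Both functionals are convex in the density and vanish at the density $1$. The entropy of $E_\Lambda f$ is at most $\langle-\log\mu(\eta|_\Lambda)\rangle_\tau$, and the Dirichlet form of its square root is bounded by moments of $\eta$. So (4) gives

$$
H_L+\mathcal D_L\le C\varepsilon L^d. \tag{7}
$$

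In the next two lemmas, $L$ is a power of $3$ with $t^{1/4}\le L\le t^{1/2}$.

**Lemma 5.** *Let $M$ be a power of $3$, and let $K>0$. If $K'$ is large enough in terms of $M$ and $K$, then for large $t$*

$$
H_L\le C_1(L/M)^2\mathcal D_L+C\varepsilon t^{-K}.
$$

*The constant $C_1$ does not depend on $M$, $K$ or $K'$.*

*Proof.* Let $\psi=(\sqrt g-1-\varepsilon^{3/4})_+$ and $m=E\psi^2$. Then $\psi^2\le\varepsilon E_\Lambda f$, and $\psi>0$ forces $E_\Lambda f>\varepsilon^{-1/4}$. Markov's and Jensen's inequalities give

$$
\operatorname{Ent}\psi^2\ge m\log\frac1{\mu(\psi>0)}\ge\tfrac14K'm\log t. \tag{8}
$$

Next, $\Phi(g)\le C\varepsilon^{3/2}+C\psi^2(1+\log_+\psi^2)$. Since $m\le1$, we also have $E[\psi^2\log_+\psi^2]\le\operatorname{Ent}\psi^2+m$. With (8), this gives

$$H_L\le C\varepsilon^{3/2}+C\operatorname{Ent}\psi^2 .$$

Split $\Lambda$ into $M^d$ cubes $\Lambda'$ of side $L/M$. Tensorization of entropy and Lemma 4 give

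$$
\operatorname{Ent}\psi^2\le C(L/M)^2\mathcal D_\Lambda(\psi)+C\sum_{\Lambda'}E\big[\psi^2(\log t+|Y_{\Lambda'}|^2)\big].
$$

By (4), there is $C_K$ such that the event $|Y_{\Lambda'}|^2>C_K\log t$ contributes at most $\varepsilon t^{-K}$ to each expectation. The remaining contribution is at most $CC_KM^dm\log t$. For large $K'$, (8) absorbs it into the left-hand side. Finally, $\mathcal D_\Lambda(\psi)\le\mathcal D_L$. ∎

**Lemma 6.** *With $k=\lceil\log^2t\rceil$, and with $C$ independent of $\varepsilon$,*

$$
\dot H_L\le-2\mathcal D_L+\frac CL\sqrt{H_{3L}\mathcal D_{3L}}+\frac{Ck^3}L\mathcal D_{3L}+O(t^{-\infty}).
$$

*Proof.* We have $\dot H_L=-\mathcal E(\tilde f,\log g)$. The moves inside $\Lambda$ give $-\mathcal E_\Lambda(g,\log g)$. This is at most $-2\mathcal D_L$, by (2) and the inequality $a\log(a/b)\ge2\sqrt a(\sqrt a-\sqrt b)$. The moves outside $\Lambda$ give nothing.

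Consider a bond $(x,x')$ with $x\in\Lambda$ and $x'\notin\Lambda$, and fix a species $i$. Put $g_z=E_\Lambda T_{z,i}\tilde f$ for every site $z$. Then $g_x=T_{x,i}g$ and $g_{x'}=ug$, where $\rho_iu$ is the conditional mean of $\eta_{x',i}$ under $\tilde\nu_\tau$, given the configuration in $\Lambda$. The bond contributes $\rho_iEj$, where

$$
j=(g_{x'}-g_x)\log(g_x/g).
$$

We need two estimates. First, for any bond $b=(z,z')$ within distance $L/2$ of $\Lambda$,

$$
\|\sqrt{g_z}-\sqrt{g_{z'}}\|^2\le CL^{-d}\mathcal D_{3L}. \tag{9}
$$

Indeed, by Jensen's inequality the left-hand side is at most $\|\nabla_{b,i}\sqrt{E_{\Lambda'}\tilde f}\|^2$ for every cube $\Lambda'$ of side $3L$ containing $\Lambda$ and $b$. There are at least $L^d$ such cubes. Averaging over them and using translation invariance gives (9).

Second,

$$
\rho_i\|\sqrt{g_{x'}}-\sqrt g\|^2\le\operatorname{Ent}E_{\Lambda\cup\{x'\}}\tilde f-\operatorname{Ent}g\le L^{-d}H_{3L}. \tag{10}
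$$

The first inequality holds because a law with mean $\rho_iu$ has relative entropy at least $\rho_i\Phi(u)\ge\rho_i(\sqrt u-1)^2$ with respect to the Poisson law of mean $\rho_i$. For the second, expand $H_{3L}$ by the chain rule, ordering the sites first along the direction $x'-x$. At least $L^d$ translates of $\Lambda\cup\{x'\}$ fit in the large cube, and in each of them the copy of $\Lambda$ precedes the copy of $x'$. Since $\mu$ is a product measure, further conditioning only increases a conditional relative entropy. This proves (10).

Now $j>0$ only if $g_x$ lies between $g$ and $g_{x'}$. Examining the two possible orders gives

$$
j\le4\max(1,\sqrt u)\,|\sqrt{g_{x'}}-\sqrt{g_x}|\,|\sqrt{g_{x'}}-\sqrt g|.
$$

Let $u_0$ be a large constant. By (9) and (10), the event $u\le u_0$ contributes at most $CL^{-d}\sqrt{H_{3L}\mathcal D_{3L}}$ to $Ej$.

On the event $u>u_0$ we use $j\le ug\log u$. Let $\bar ug$ be the average of $g_z$ over the $k$ sites that start at $x'$ and continue outwards in a straight line. By (9) and convexity,

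$$\|\sqrt{ug}-\sqrt{\bar ug}\|^2\le Ck^2L^{-d}\mathcal D_{3L}.$$

By (4) and Jensen's inequality, the $\tilde\nu_\tau$-averages of $e^{cu}$ and $e^{ck\bar u}$ are at most $C$ and $e^{Ck}$ respectively. For large $u_0$, the event $\{u>k\}\cup\{\bar u>u_0/4\}$ thus has $\tilde\nu_\tau$-probability at most $Ce^{-ck}$. Its contribution is $O(t^{-\infty})$, by Cauchy–Schwarz.

On the rest of $\{u>u_0\}$ we have $j\le4(\log k)(\sqrt{ug}-\sqrt{\bar ug})^2$. Summing over the $CL^{d-1}$ boundary bonds proves the lemma. ∎

### 3.3 Iteration over scales

We now prove Proposition 3. We use

$$L^{-1}\sqrt{H\mathcal D}\le M^{-1}\mathcal D+ML^{-2}H$$

in Lemma 6, and then Lemma 5 at the scale $3L$. For large $t$ this gives

$$
\dot H_L\le-2\mathcal D_L+\vartheta\,\mathcal D_{3L}+C\varepsilon t^{-K},\qquad\vartheta=C_2/M,
$$

where $C_2$ does not depend on $M$.

Let $L_0$ be the least power of $3$ that is at least $t^{1/2-\gamma}$. Put $L_j=3^jL_0$ and $n=\lfloor\frac\gamma2\log_3t\rfloor$. Choose $M$, depending only on $\gamma$ and $K$, so large that $M^2\ge C_1$, $\vartheta\le\frac12$ and $\vartheta^{n+1}\le t^{-K}$. Then choose $K'$ as in Lemma 5.

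By Lemma 5 and (7), the sum $\mathcal H=\sum_{j=0}^n\vartheta^jH_{L_j}$ obeys

$$
\begin{aligned}
\dot{\mathcal H}&\le-\sum_{j=0}^n\vartheta^j\mathcal D_{L_j}+\vartheta^{n+1}\mathcal D_{L_{n+1}}+C\varepsilon t^{-K}\\
&\le-L_n^{-2}\mathcal H+C\varepsilon t^{d/2-K}.
\end{aligned}
$$

Now $L_n^2\le9t^{1-\gamma}$ and $\mathcal H(0)\le C\varepsilon t^{d/2}$. Hence $H_{L_0}\le C\varepsilon t^{d/2+1-K}$ for $\tau\in[t/2,t]$.

Where $E_\Lambda f>3/\varepsilon$, we have $g\ge3$, and so $\Phi(g)\ge c\varepsilon E_\Lambda f$. Therefore

$$
\nu_\tau(\mathcal A)\le3t^{K'}\mu(\mathcal A)+Ct^{d/2+1-K}.
$$

Since $K$ was arbitrary, the proposition follows. ∎

## 4. The approach to equilibrium

In this section $E_k$ is the conditional expectation on the cube $Q_k=[-k,k]^d$.

### 4.1 Localization

The following is a form of the cutoff estimate of [8]. We include a proof because our dynamics need not be reversible.

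**Lemma 7.** *If $g$ depends only on $Q_r$, then for $R\ge r$, $s\ge1$ and $0\le\sigma\le s$,*

$$
\|(1-E_R)P_\sigma g\|^2\le C\sqrt s\,e^{-(R-r)/\sqrt s}\|g\|^2 .
$$

*Proof.* Put $u=P_\sigma g$ and $\Theta_k=\|u\|^2-\|E_ku\|^2$. For the bonds $b=(x,x')$ leaving $Q_k$,

$$
\nabla_{b,i}E_ku=E_k\nabla_{b,i}u+E_k\partial_{x',i}u,\qquad\sum_{b,i}\rho_i\|E_k\partial_{x',i}u\|^2\le2(\Theta_k-\Theta_{k+1}). \tag{11}
$$

The inequality is Bessel's, since $E_k\partial_{x',i}u=E_k[(\eta_{x',i}/\rho_i-1)u]$.

We have $\dot\Theta_k=-2\mathcal D(u)+2\mathcal E(E_ku,u)$. The moves inside $Q_k$ contribute $\mathcal D_{Q_k}(E_ku)\le\mathcal D_{Q_k}(u)$ to $\mathcal E(E_ku,u)$, and the moves outside contribute nothing. Let $d_j$ be the part of $\mathcal D(u)$ carried by the bonds leaving $Q_j$. Then (11) gives

$$
\dot\Theta_k\le-2\sum_{j>k}d_j+C\sqrt{d_k(\Theta_k-\Theta_{k+1})}.
$$

Set $\omega_k=e^{(k-r)/\sqrt s}$ and $Z=\sqrt s\,\|u\|^2+\sum_{k\ge r}\omega_k\Theta_k$. In the resulting bound on $\dot Z$, each $d_k$ with $k\ge r$ has a negative coefficient of size at least $c\sqrt s\,\omega_k$. Young's inequality and a summation by parts give

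$$\dot Z\le Cs^{-1/2}\sum_{k\ge r}\omega_k(\Theta_k-\Theta_{k+1})\le CZ/s .$$

Since $Z(0)=\sqrt s\,\|g\|^2$, the lemma follows. ∎

### 4.2 Reduction to the conserved modes

We use the Fock representation of $L^2(\mu)$ [20]. Write $\alpha=(x,i)$ and $\rho_\alpha=\rho_i$. Every $g$ is an orthogonal sum of components $g_k$ of degree $k$, spanned by products of Charlier polynomials. We identify $g_k$ isometrically with a symmetric $k$-particle kernel, the one-particle norm being $(\sum\rho_\alpha z_\alpha^2)^{1/2}$.

The annihilation operators are $\sqrt{\rho_\alpha}\,\partial_\alpha$, and the degree operator is $\sum\rho_\alpha\partial_\alpha^*\partial_\alpha$. The coherent state

$$e(z)=\prod_\alpha(1+z_\alpha)^{\eta_\alpha}e^{-\rho_\alpha z_\alpha}$$

has kernels $z^{\otimes k}/\sqrt{k!}$, and satisfies

$$
\partial_\alpha e(z)=z_\alpha e(z),\qquad e(z+z')=\exp\Big(\sum\rho_\alpha z'_\alpha\partial_\alpha^*\Big)e(z). \tag{12}
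$$

The hopping part $\mathcal L_0$ of the generator acts as $\Delta$ on each argument of a kernel.

Let $\Pi$ be the projection of $\mathbb R^S$ onto $\mathcal V$ that is orthogonal for the weights $\rho$. Let $\bar P_s$ apply $e^{s\Delta}\Pi$ to each argument of each kernel, and let $\bar P_s^{\le m}$ keep only the degrees up to $m$. Comparisons with a semigroup of this type are used in [9, 10].

If $g$ depends only on $Q_r$ and $1\le s\le N$, then

$$
\|\bar P_sg_k\|\le(Cr/\sqrt s)^{kd/2}\|g_k\|, \tag{13}
$$

because the squared Hilbert–Schmidt norm of $e^{s\Delta}1_{Q_r}$ is $|Q_r|G_{2s}(0)$.

**Lemma 8.** *There is $\beta\in(0,1/4)$ with the following property. For each $\gamma>0$ there is $m$ such that, if $g$ depends only on $Q_r$, with $1\le r\le s^{1/2-\gamma}$ and $s\le N$, then*

$$
\|(P_s-\bar P_s^{\le m})g\|\le Cs^{-\beta}\|g\| .
$$

*Proof.* Take $g$ bounded, with $\|g\|=1$. Let $p\ge2$ bound the number of particles in a complex, and let $\omega=1/(20p)$. Up to rounding, put

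$$
n=s^\omega,\qquad\ell=s^{1/2-\omega},\qquad R=s^{1/2+\omega/4}.
$$

Call a one-particle function *slow* if it takes values in $\mathcal V$ and contains only wave numbers up to $1/\ell$. Let $J$ be the orthogonal projection on the space $\mathcal S$ of vectors of degree at most $n$ built from slow functions.

*Step 1: $P_sg$ is close to $\mathcal S$.* Let $w=E_RP_sg$. By Lemma 7, $\|P_sg-w\|=O(s^{-\infty})$. By (3) and (11), $\mathcal D(w)\le C/s$.

Since $\partial_{x,i}w=0$ outside $Q_R$, the Poincaré inequality in the variable $x$ gives

$$\sum\rho_\alpha\|\partial_\alpha w\|^2\le CR^2/s .$$

So the part of $w$ of degree above $n$ has squared norm at most $CR^2/(sn)=Cs^{-\omega/2}$. The part containing a wave number above $1/\ell$ has squared norm at most $C\ell^2\mathcal D(w)\le Cs^{-2\omega}$.

It remains to bound the part of $w^{\le n}$ with an argument orthogonal to $\mathcal V$. The quadratic form $\sum_{y\to y'}((y-y')\cdot z)^2$ has kernel $\mathcal V$. The squared norm of this part is therefore at most

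$$C\sum_{x,\,y\to y'}\|(y-y')\cdot\partial_xw^{\le n}\|^2 .$$

Now $\nabla_x^{yy'}$ equals $(y-y')\cdot\partial_x$ plus monomials in $\partial_x$ of degrees $2$ to $p$. Apply this identity to $w$ and project on degrees below $n$. With $v=w^{\le n+p}$, the last sum is at most

$$
C\mathcal D(w)+Cn^{p-2}\sum_{x,i,j}\|\partial_{x,i}\partial_{x,j}v\|^2 .
$$

Averaging along a line of $\ell$ sites gives, for any $v'$ and $x$,

$$
\|\partial_{x,i}v'\|^2\le C\ell^{-1}\sum_{x'}\|\partial_{x',i}v'\|^2+C\ell\sum_b\|\nabla_{b,i}v'\|^2 .
$$

Take $v'=\partial_{x,j}v$ and sum over $x$. As $\mathcal L_0$ preserves degrees, the result is at most $C(n^2/\ell+n\ell/s)$. The part under consideration thus has squared norm at most $Cn^p/\ell$. Altogether,

$$\|(1-J)P_sg\|\le Cs^{-\omega/4}.$$

*Step 2: the evolution on $\mathcal S$.* The operators $\partial_\alpha$ preserve $\mathcal S$. On this space,

$$\|\partial_\alpha\|\le C(n\ell^{-d})^{1/2},\qquad \|\nabla_{b,i}\|\le C\ell^{-1}(n\ell^{-d})^{1/2}.$$

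For $v\in\mathcal S$ we also have $\sum\|\partial_\alpha v\|^2\le Cn\|v\|^2$ and $\sum\|\nabla_{b,i}v\|^2\le Cn\ell^{-2}\|v\|^2$. Define

$$
A_\alpha=e^{\partial_\alpha}-1-\partial_\alpha,\qquad B_{x,i}=e^{\partial_{x,i}}\sum_{x'\sim x}\big(e^{\partial_{x',i}-\partial_{x,i}}-1-\partial_{x',i}+\partial_{x,i}\big).
$$

Both start at second order, so

$$
\sum\|A_\alpha v\|^2\le Cn^2\ell^{-d}\|v\|^2,\qquad\sum\|B_\alpha v\|^2\le Cn^2\ell^{-d-4}\|v\|^2 .
$$

On $\mathcal S$, define the finite sum

$$
\iota=\sum_{j\ge0}\frac1{j!}\sum_{\alpha_1,\dots,\alpha_j}\Big(\prod_l\rho_{\alpha_l}\partial^*_{\alpha_l}\Big)\Big(\prod_lA_{\alpha_l}\Big).
$$

For vectors $v_\alpha$ of degree below $n$, one has $\|\sum\rho_\alpha\partial^*_\alpha v_\alpha\|^2\le Cn\sum\|v_\alpha\|^2$. The $j$th term of $\iota$ thus has norm at most $(Cn^{3/2}\ell^{-d/2})^j/j!$. Hence $\|\iota-1\|\le Cn^{3/2}\ell^{-d/2}$.

Let $\theta$ be slow. By (12), $\iota e(\theta)=e(e^\theta-1)$, order by order in $\theta$ up to order $n$. The right-hand side is a multiple of $\exp\sum\theta_x\cdot\eta_x$, which no reaction changes. The reaction part of $\mathcal L^*$ therefore annihilates it, and

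$$
\begin{aligned}
\mathcal L^*\iota\,e(\theta)&=\sum\rho_\alpha(\Delta e^\theta)_\alpha\,\partial^*_\alpha\,\iota e(\theta),\\
\iota\mathcal L_0\,e(\theta)&=\sum\rho_\alpha(e^\theta\Delta\theta)_\alpha\,\partial^*_\alpha\,\iota e(\theta).
\end{aligned}
$$

The Taylor coefficients of the $e(\theta)$ span $\mathcal S$. It follows that, on $\mathcal S$,

$$\mathcal L^*\iota-\iota\mathcal L_0=\sum\rho_\alpha\partial_\alpha^*\,\iota\,B_\alpha .$$

This operator has norm at most $Cn^{3/2}\ell^{-2-d/2}$. Duhamel's formula gives

$$
\|(P_s^*-\bar P_s)J\|\le Cn^{3/2}\ell^{-d/2}(1+s\ell^{-2})\le Cs^{4\omega-1/4}.
$$

Taking adjoints gives the same bound for $J(P_s-\bar P_s)$.

*Step 3.* Wave numbers above $1/\ell$ are damped by a factor $e^{-cs/\ell^2}$. With (13), this gives $\|(1-J)\bar P_sg\|=O(s^{-\infty})$. By (13) again, $\|(\bar P_s-\bar P_s^{\le m})g\|\le Cs^{-\gamma m/2}$. The lemma follows with $\beta=\omega/4$ and $m\ge2\beta/\gamma$. ∎

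### 4.3 Decay in the equilibrium state

We shall use the standard fact that, for $u$ of degree at most $m$ and $2\le q<\infty$,

$$
\|u\|_q\le C_{m,q}\|u\|. \tag{14}
$$

To see this, order the variables $\eta_\alpha$. Each martingale difference of $u$ is a sum of non-constant Charlier polynomials in one variable, multiplied by functions of lower degree in the earlier variables. Burkholder's and Minkowski's inequalities then give (14) by induction on $m$.

The small gain in Lemma 8 can be iterated from scale to scale, as in the method of Avellaneda and Lin [21].

**Proposition 9.** *Let $F$ be a local observable that is orthogonal to the constants and to every $\chi_x$. Put $b=\min(d+1,3d/2)$ if $\hat F''(\bar\chi)=0$, and $b=d$ otherwise. Then, for $2\le q<\infty$ and $0<b'<b$,*

$$
\|P_sF\|_q\le Cs^{-b'/2}\qquad(1\le s\le N).
$$

*Proof.* Choose $\gamma>0$ so small that $b\gamma\le\beta/q$ and $b'<b(1-\gamma)$. Put

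$$s'=s^{1-2\gamma},\qquad r=\lfloor s^{1/2-\gamma+\gamma^2}\rfloor,\qquad g=E_rP_{s'}F .$$

Lemma 7 and Hölder's inequality give $\|P_{s'}F-g\|_q=O(s^{-\infty})$.

Apply Lemma 8 with $\gamma/2$. The operator $(P_s-\bar P_s^{\le m})E_r$ has norm at most $Cs^{-\beta}$ on $L^2$. By (14) it has norm at most $C$ on $L^{2q}$. By Riesz–Thorin, its norm on $L^q$ is at most $Cs^{-\beta/q}$. Using (14) again,

$$
\|P_{2s}F\|_q\le Cs^{-\beta/q}\|g\|_q+C\|\bar P_sg\|+O(s^{-\infty}). \tag{15}
$$

The span of the constants and the $\chi_x$ is preserved by $\mathcal L^*$ and by $E_r$. So $g$ is orthogonal to it, which means that $g_0=0$ and $\bar P_sg_1=0$. By (13), $\|\bar P_sg\|\le C(r/\sqrt s)^d\|g\|$.

Suppose now that $\hat F''(\bar\chi)=0$. The degrees three and higher contribute at most $C(r/\sqrt s)^{3d/2}\|g\|$, so only $g_2$ needs attention. For a constant unit vector $\theta\in\mathcal V$, let

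$$
\mathcal Q(u)=\frac{d^2}{d\lambda^2}\big(u,e(e^{\lambda\theta}-1)\big)\Big|_{\lambda=0}=\sqrt2\,(u_2,\theta\otimes\theta)+(u_1,\theta^2).
$$

The measures $e(e^{\lambda\theta}-1)\mu$ are the equilibria of section 2.1. Orthogonality to the $\chi_x$ gives $\hat F'(\bar\chi)=0$. Hence $\mathcal Q(P_{s'}F)=\mathcal Q(F)=0$.

If $u$ depends only on $Q_k$, then $|\mathcal Q(u)|\le Ck^d\|u\|$. Apply this to $(E_{k+1}-E_k)P_{s'}F$ for each $k\ge r$, and use Lemma 7. We obtain $\mathcal Q(g)=O(s^{-\infty})$, and so

$$
|(g_2,\theta\otimes\theta)|\le Cr^{d/2}\|g\|+O(s^{-\infty}).
$$

This bounds the sum over all positions of the kernel $\Pi^{\otimes2}g_2$. That kernel has $\ell^1$ norm at most $Cr^d\|g\|$. For $x\in Q_r$ we have

$$\|G_s\|_{\ell^2}\le Cs^{-d/4},\qquad \|G_s(\cdot-x)-G_s\|_{\ell^2}\le Crs^{-d/4-1/2}.$$

Replacing both heat kernels in $\bar P_sg_2$ by centred ones therefore gives

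$$
\|\bar P_sg_2\|\le C\big[(r/\sqrt s)^{d+1}+s^{-d/4}\big]\|g\|+O(s^{-\infty}).
$$

In both cases, (15) becomes

$$
\|P_{2s}F\|_q\le Cs^{-b\gamma(1-\gamma)}\|P_{s'}F\|_q+O(s^{-\infty}).
$$

Let $\mathcal M=\sup_{1\le s\le N}s^{b'/2}\|P_sF\|_q$, which is finite. Multiplying the last inequality by $(2s)^{b'/2}$ bounds the result by $Cs^{\gamma[b'-b(1-\gamma)]}\mathcal M+C$. The coefficient of $\mathcal M$ is below $1/2$ once $s$ exceeds a constant. Thus $\mathcal M\le\mathcal M/2+C$. ∎

### 4.4 From equilibrium to the quench

**Proposition 10.** *Let $F$ be a local observable, $0<\gamma<1/4$ and $K>0$. There is $q<\infty$ such that, for large $t\le N$ and $s=t^{1-4\gamma}$,*

$$
|\langle F\rangle_t|\le t^\gamma\|P_sF\|_q+Ct^{-K}.
$$

*Proof.* By (4), replacing $F$ by $g=F1_{|F|\le t}$ changes both sides by $O(t^{-\infty})$. Put $k=\lfloor t^{1/2-\gamma}/4\rfloor$ and $u=P_\sigma g$, for $0\le\sigma\le s$. Then

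$$
\frac d{d\sigma}\langle E_ku\rangle_{t-\sigma}=\langle\mathcal R\rangle_{t-\sigma},\qquad\mathcal R=E_k\mathcal Lu-\mathcal LE_ku .
$$

The moves inside $Q_k$ commute with $E_k$, and the moves outside contribute to neither term. Only the bonds leaving $Q_k$ remain. So $\mathcal R$ depends only on $Q_{k+1}$, and $\langle\mathcal R^2\rangle_{t-\sigma}\le Ct^{d+2}$ by (4) and $|u|\le t$.

The generators of these bonds annihilate $E_{k-1}u$, and they are bounded from $L^2(\mu)$ to $L^1(\mu)$. Lemma 7 therefore gives

$$
E|\mathcal R|\le Ck^d\|u-E_{k-1}u\|=O(t^{-\infty}).
$$

For any $K_1$, Proposition 3 now shows that $\nu_{t-\sigma}(|\mathcal R|>t^{-K_1})\le2t^{-K_1}$. By Cauchy–Schwarz, $\langle\mathcal R\rangle_{t-\sigma}=O(t^{-\infty})$. Hence

$$
\langle g\rangle_t=\langle E_kP_sg\rangle_{t-s}+O(t^{-\infty}).
$$

The function $E_kP_sg$ is bounded by $t$. Its modulus exceeds $t^\gamma\|P_sg\|_q$ with $\mu$-probability at most $t^{-\gamma q}$. Apply Proposition 3 with exponent $K+1$, and choose $q$ so that $\gamma q\ge K'+K+1$. ∎

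### 4.5 The amplitude

We can now prove Theorem 1. From any local observable $F$, subtract $\hat F(\bar\chi)$ and the orthogonal projection of $F$ on the variables $\chi_x-\bar\chi$. This projection is local, has mean zero at all times, and does not change $\hat F''$.

Propositions 9 and 10 apply to the remainder. Taking $\gamma$ small gives

$$
\hat F''(\bar\chi)=0\quad\Longrightarrow\quad\langle F\rangle_t=\hat F(\bar\chi)+O(t^{-d/2-\delta}). \tag{16}
$$

For general $F$, the $j$th time derivative of $\langle F\rangle_t$ is $\langle\mathcal L^jF\rangle_t$. The same two propositions, with (3), give for every $j\ge0$ and $\epsilon>0$

$$
\frac{d^j}{dt^j}\big(\langle F\rangle_t-\hat F(\bar\chi)\big)=O\big((1+t)^{-d/2-j+\epsilon}\big). \tag{17}
$$

Consider the matrix-valued observable

$$
\mathcal G=(\chi_0-\bar\chi)(\chi_0-\bar\chi)^T-W\operatorname{diag}(\eta_0)W^T .
$$

Its equilibrium average is $(\chi-\bar\chi)(\chi-\bar\chi)^T$. Applying (16) to $F-\frac12\operatorname{tr}[\hat F''(\bar\chi)\mathcal G]$ gives

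$$
\langle F\rangle_t=\hat F(\bar\chi)+\tfrac12\operatorname{tr}\big[\hat F''(\bar\chi)\langle\mathcal G\rangle_t\big]+O(t^{-d/2-\delta}). \tag{18}
$$

The average of $\mathcal G$ is computed as in [4]. Put

$$\Omega(t)=W\operatorname{diag}(\langle\eta_0\rangle_t)W^T,\qquad c_t(x)=\mathrm{Cov}_t(\chi_0,\chi_x)-\Omega(t)1_{x=0}.$$

Reactions do not change $\chi$. Applying the hopping generator to $\chi_0\chi_x^T$ gives the exact equation $\dot c_t=2\Delta c_t-\dot\Omega(t)1_{x=0}$. Hence

$$
\langle\mathcal G\rangle_t=c_t(0)=\sum_xG_{2t}(x)c_0(x)-\int_0^tG_{2(t-\tau)}(0)\,\dot\Omega(\tau)\,d\tau .
$$

For $t\le N$ and $\tau\le t/2$, the Fourier representation of the heat kernel gives

$$
G_{2(t-\tau)}(x)=(8\pi t)^{-d/2}\Big[1+O\Big(\frac{1+|x|}{\sqrt t}+\frac\tau t\Big)\Big].
$$

By (H4), the sum over $x$ equals $(8\pi t)^{-d/2}(\Sigma_0-\Omega(0))+O(t^{-d/2-1/2})$.

By (17), $\dot\Omega(\tau)=O((1+\tau)^{-d/2-1+\epsilon})$ and $\Omega(t/2)=\Sigma_\infty+O(t^{-d/2+\epsilon})$. The integral over $[0,t/2]$ is therefore

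$$(8\pi t)^{-d/2}(\Sigma_\infty-\Omega(0))+O(t^{-d/2-1/2+\epsilon}).$$

The integral over $[t/2,t]$ is of the order of this error, since $G_{2u}(0)\le C(1+u)^{-d/2}$. Thus

$$
\langle\mathcal G\rangle_t=(8\pi t)^{-d/2}(\Sigma_0-\Sigma_\infty)+O(t^{-d/2-1/2+\epsilon}).
$$

Inserting this in (18) proves Theorem 1. ∎

## 5. Applications and extensions

In this section $\simeq$ denotes equality up to $O(t^{-d/2-\delta})$. The initial densities are $a_0,b_0,c_0$, and the equilibrium densities are $a_\infty,b_\infty,c_\infty$.

### 5.1 Networks with one conservation law

Suppose that $\mathcal V$ is spanned by a vector of masses $w$, and put $M_j=\sum_iw_i^j\rho_i$. Along the equilibria $\rho_ie^{w_i\theta}$ we have $d\chi/d\theta=M_2$ and $d^2\chi/d\theta^2=M_3$ at $\theta=0$. Theorem 1 gives

$$
\langle\eta_{0,i}\rangle_t-\rho_i\simeq\frac{w_i\rho_i(w_iM_2-M_3)}{2M_2^3}\,(\Sigma_0-M_2)\,(8\pi Dt)^{-d/2}. \tag{19}
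$$

When $\Sigma_0\ne M_2$, species lighter than $M_3/M_2$ and species heavier than $M_3/M_2$ approach equilibrium from opposite sides.

Formula (19) applies to the aggregation reactions $A_m+A_n\rightleftharpoons A_{m+n}$, with $m+n\le S$ and rates in detailed balance. It also applies, for all positive rates, to the cycle $A+A\to B\to C\to A+A$, in which no step is reversible. In both cases the equations in (H3) leave one free parameter, which the mass fixes.

For $A+A\rightleftharpoons C$, with forward rate $k_+$ and backward rate $k_-$, put $\sigma=4k_+a_\infty+k_-$. A Poisson initial state has $\Sigma_0-M_2=2(c_0-c_\infty)$, and (19) becomes

$$
\langle\eta_{0,C}\rangle_t-c_\infty\simeq\frac{2k_+k_-^2}{\sigma^3}\,(c_0-c_\infty)(8\pi Dt)^{-d/2}. \tag{20}
$$

### 5.2 The reaction $A+B\rightleftharpoons C$

The conserved densities are $u=a+c$ and $v=b+c$. Conditions (H1)–(H3) hold when both are positive. For a Poisson initial state, $\Sigma_0-\Sigma_\infty$ has zero diagonal and off-diagonal entries $c_0-c_\infty$.

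The amplitude thus involves only the mixed derivative $c_{uv}$ of the solution of $k_+(u-c)(v-c)=k_-c$. With $\sigma=k_+(a_\infty+b_\infty)+k_-$, we find

$$
\langle\eta_{0,C}\rangle_t-c_\infty\simeq\frac{k_+k_-(\sigma+2k_+c_\infty)}{\sigma^3}\,(c_0-c_\infty)(8\pi Dt)^{-d/2}. \tag{21}
$$

Equations (20) and (21) are the formulae predicted in [4]. They hold in particular when no $C$ particle is present initially.

### 5.3 Other initial conditions and monotonicity

Suppose that part of the reactants is initially laid down as a Poisson field of $A$–$A$ pairs for (20), or of $A$–$B$ pairs for (21), with density $n_0$ and bounded separation. Each pair contributes to $\Sigma_0$ exactly as a $C$ particle does. The factor $c_0-c_\infty$ is then replaced by $c_0+n_0-c_\infty$.

A deterministic initial state has $\Sigma_0=0$. If $A+A\rightleftharpoons C$ starts with exactly one $C$ on each site, (19) shows that the $C$ density ends below $c_\infty$. Since it starts above $c_\infty$, it must overshoot.

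Finally, let $\mathcal R(t)$ be the error term in (1). By (17), $\ddot{\mathcal R}=O(t^{-d/2-2+\epsilon})$. Taylor's formula with a step $t^{1-\delta/2}$ then gives

$$\dot{\mathcal R}=O(t^{-d/2-1-\delta/2+\epsilon}).$$

The asymptotic law may therefore be differentiated. If the amplitude is a fixed non-zero number, $\langle F\rangle_t$ is strictly monotonic on $t_0\le t\le N/D$, with $t_0$ independent of $N$.

## 6. Discussion and concluding remarks

Theorem 1 shows that the long-time tail depends on the reactions only through their conservation laws and the equilibrium function $\hat F$. It depends on the initial state only through $\bar\chi$ and $\Sigma_0$. Neither detailed balance nor a small parameter is needed.

The main restriction is the common diffusion constant. It is essential in Lemma 2, and it is used again in section 4 to close the equations for the conserved modes. The amplitudes predicted in [4, 5] for unequal diffusion constants are not proved here. For positive but unequal constants, the arguments of section 3 would be unchanged once the bounds (4) were known.

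Our error exponent is probably not optimal, since the corrections are expected to be of order $t^{-d}$ or $t^{-d/2-1}$ [4]. Monotonicity at all times for Poisson initial states, also expected in [4], remains open.
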